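\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\Cbb}{\mathbb{C}}
\newcommand{\Zbb}{\mathbb{Z}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\cl}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\title{Any two hyperbolic 3-manifolds are related\\ by drilling and filling geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Coulson, Goodman, Hodgson and Neumann conjectured that any two hyperbolic 3-manifolds are related by a sequence of hyperbolic drillings and fillings. We prove that any two oriented hyperbolic 3-manifolds of finite volume are joined by a finite sequence in which each step removes or inserts one simple closed geodesic. It follows that any two closed ones are related by Dehn surgeries in which both the knot and its dual are geodesics.
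\end{abstract}

\section{Introduction}

By a \emph{hyperbolic manifold} we mean a connected, oriented, complete hyperbolic 3-manifold of finite volume without boundary, up to orientation-preserving isometry. If $\gamma$ is a simple closed geodesic in a hyperbolic manifold $N$, then $N\setminus\gamma$ is again a hyperbolic manifold \cite{kojima,sakai}. We call the passage from $N$ to $N\setminus\gamma$ a \emph{hyperbolic drilling} and its inverse a \emph{hyperbolic filling}. We write $\sim$ for the equivalence relation generated by
\[ N\sim N\setminus\gamma . \]

\subsection{The bootstrapping conjecture}

The simplicial formula for the eta invariant \cite{mn,ouyang} applies to the hyperbolic Dehn fillings of a cusped manifold, but it contains an undetermined constant. The program Snap finds such constants by moving from one manifold to another, starting from a manifold whose invariant is known. The Chern--Simons invariant was computed in the same way before \cite{neumann}. The authors of Snap conjectured that one can get everywhere.

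\begin{conj}[{Coulson--Goodman--Hodgson--Neumann \cite[\S5]{cghn}}]\label{conj}
Any two hyperbolic manifolds are related by a finite sequence of hyperbolic drillings and fillings.
\end{conj}

We understand the conjecture with the definitions above. Thus at each step the filled manifold is the completion of an incomplete hyperbolic structure on the drilled one, so it is a point of the hyperbolic Dehn surgery space. One could ask in addition that this point be joined to the complete structure by a path in that space. We make no claim about that stronger requirement.

\subsection{Dehn surgery and geodesic knots}

The basic source of equivalent manifolds is the hyperbolic Dehn surgery theorem.

\begin{thm}[\cite{thurston}]\label{thm:thurston}
Let $N$ be a cusped hyperbolic manifold. After finitely many slopes are excluded on each cusp, every Dehn filling of some or all of the cusps is hyperbolic, and the cores of the solid tori are geodesics.
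\end{thm}

We call such a filling \emph{long}. Filling one cusp at a time, we see that a long filling of $N$ is equivalent to $N$. When $N$ has one cusp, at most $60$ slopes need to be excluded \cite{hk}. Nothing is asserted about the core of an excluded filling that happens to be hyperbolic. If the cores are not required to be geodesics, then connectivity is a theorem of Hoffman and Walsh.

\begin{thm}[{\cite[Theorem 7.4]{hw}}]\label{thm:hw}
Up to orientation, any two closed hyperbolic manifolds are joined by a finite sequence of closed hyperbolic manifolds in which consecutive terms are Dehn fillings of a common one-cusped hyperbolic manifold.
\end{thm}

As Hoffman and Walsh point out, their surgery knots need not be embedded geodesics. The difficulty is that the isotopy class of a geodesic is rarely known. An exception was found by Kuhlmann \cite{kuhlmann}, who described simple closed geodesics that follow a cusp-to-cusp geodesic and close up by spiralling in the cusp. As far as we know, it has been open even whether $\sim$ has finitely many classes.

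\subsection{Overview}

Our goal is to prove Conjecture \ref{conj}, that is, to show that $\sim$ has a single class (Theorem \ref{thm:main}). By Theorem \ref{thm:hw} it is enough to show that a one-cusped manifold $M$ is equivalent to \emph{every} hyperbolic Dehn filling $Y$ of $M$, whether or not the core is a geodesic.

In Section \ref{sec:lines} we extend Kuhlmann's construction to a finite family of geodesics, and we find such a family in $M$ whose exterior is a handlebody. Together with the core, it forms a spine of a Heegaard splitting of $Y$. In Section \ref{sec:closures} we attach an equivalence class $\cl{\Gamma}$ of hyperbolic manifolds to each hyperbolic trivalent graph $\Gamma$. In Section \ref{sec:heegaard} we show that $\cl{\Gamma}$ is the same for all hyperbolic spines of Heegaard splittings of $Y$, and that this class contains both $M$ and $Y$. The main geometric step is to realize an edge move on $\Gamma$ by one filling and one drilling, along the two one-sided curves of a twice-punctured projective plane.

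\section{Geodesic lines}\label{sec:lines}

Let $N$ be a cusped hyperbolic manifold. A \emph{line} is an embedded complete geodesic both of whose ends run out cusps. Let $\Ecal$ be a finite family of disjoint lines. We always take the cusp neighborhoods so small that they meet $\Ecal$ only in vertical rays, and we identify the \emph{ends} of $\Ecal$ with the feet of these rays.

Fix a slope $u$ on each cusp, and use upper half-space coordinates in which that cusp is at $\infty$ and $u$ acts by $z\mapsto z+1$. Then $\im z$ descends to a map from the cusp torus to a circle. We call it the \emph{level}, and its fibers \emph{level curves}. The family $\Ecal$ is \emph{generic} if distinct ends in the same cusp have distinct levels.

We write $x^*$ for the other end of the line $e$ ending at $x$, and we use the same letters for lifts to $\Cbb$. The vertical geodesics over $x$ and $x^*$ are two lifts of $e$, related by a transformation
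\begin{equation}\label{eqn:a}
z\longmapsto x^*+\frac{a(e)}{z-x},\qquad a(e)\in\Cbb\setminus\{0\}.
\end{equation}

\subsection{Joining lines}

Let $x$ and $y$ be ends of different levels in the same cusp, belonging to lines $e$ and $e'$. Let $J$ be one of the two closed intervals bounded by their levels. Lift $x$ and $y$ so that the segment $\sigma_n$ from $x$ to $y+n$ projects homeomorphically onto $J$, and put $v_n=y+n-x$. Delete the rays over $x$ and $y$ and connect their feet by $\sigma_n$. We call the result the \emph{$n$-th join}. For a single line, the following is essentially in \cite{kuhlmann}.

\begin{lem}\label{lem:join}
Suppose that $J$ contains the level of no other end. If $|n|$ is large, then the $n$-th join is isotopic, in the complement of the other lines, to a line (if $e\neq e'$) or to a simple closed geodesic (if $e=e'$). The isotopy moves the remaining ends by $O(1/n)$.
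\end{lem}

\begin{proof}
If $e\ne e'$, take the projection of the geodesic with endpoints $x$ and $y+n$. By (\ref{eqn:a}) its ends are
\begin{equation}\label{eqn:ends}
p_n=x^*+a(e)/v_n \quad\text{and}\quad q_n=y^*-a(e')/v_n .
\end{equation}
If $e=e'$, take the projection of the axis of the deck transformation $z\mapsto y+n+a(e)/(z-x)$. Its fixed points are $x+O(1/n)$ and $y+n+O(1/n)$.

In both cases the part of the geodesic outside the cusp neighborhoods converges smoothly to that of $e\cup e'$. The rest consists of the rays over $p_n$ and $q_n$, if any, and of one arc of a semicircle. This arc lies over a segment whose endpoints are $O(1/n)$-close to those of $\sigma_n$. The level is strictly monotone on the segment and covers an interval close to $J$. Hence the vertical region between the arc and the cusp torus is an embedded disk missing all the other rays. So the geodesic is embedded, and pushing the arc across this disk gives a small perturbation of the join.
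\end{proof}

Now let $\Ecal$ be generic. Remove from $N$ the cusp neighborhoods and open tubes about the lines. From the boundary of what remains, delete a meridian of each tube, one level curve in each gap between consecutive ends, and the tori that contain no end. Call the result $X(\Ecal)$. Its boundary consists of thrice-punctured spheres $F_x$, one for each end $x$. The punctures of $F_x$ are the meridian and the two level curves just below and just above $x$.

In each cusp, regard the circle of levels as the boundary of a disk. A \emph{pairing} joins the ends in pairs by disjoint chords in these disks. It is \emph{connected} if the lines and chords together form one cycle. Given a pairing, glue $F_x$ to $F_y$ for each chord $xy$ by an orientation-reversing map which matches the meridians and exchanges ``below'' with ``above''. Call the resulting manifold $N(\Ecal)$.

\begin{prop}\label{prop:lines}
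If $\Ecal$ is generic, the pairing is connected, and $N(\Ecal)$ is hyperbolic, then $N(\Ecal)\sim N$.
\end{prop}

\begin{proof}
Identify each cusp neighborhood with $S^1\times(D\setminus\{o\})$, where $S^1$ has slope $u$, $D$ is the disk above, and $o$ lies on no chord. Each chord cuts off an interval of $\partial D$ on the side away from $o$. Number the chords so that whenever two intervals are nested, the inner one comes first.

Apply Lemma \ref{lem:join} to the chords in this order, with integers $n_1,n_2,\dots$, shrinking the cusp neighborhoods each time. The remaining ends move arbitrarily little, so their cyclic order is preserved and the hypothesis of the lemma holds at each step. Since the pairing is connected, only the last step closes up a line. We obtain a simple closed geodesic $\gamma$. It is isotopic to the union of the truncated lines and of arcs projecting homeomorphically onto the chords, where the $k$-th arc winds $n_k$ times around $S^1$ relative to a fixed one. Note that $n_k$ may be chosen arbitrarily large after $n_1,\dots,n_{k-1}$.

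In each region $R$ cut out of $D$ by the chords, choose a point $o_R$, taking $o_R=o$ if $o\in R$. Join it by a star to the gaps in $\partial R$. Let $L$ be the link formed by the circles $S^1\times\{o_R\}$ with $o_R\neq o$. Removing $L$ from $N\setminus\gamma$ has the same effect as removing $S^1\times(\text{the stars})$. What is then left of the cusp neighborhoods is one product $F_x\times[0,1]$ for each chord $xy$, running from $F_x$ to $F_y$. Therefore
\[ N\setminus(\gamma\cup L)\cong N(\Ecal). \]
Changing $n_k$ twists the $k$-th product in the direction $u$. So under this identification the meridian of $S^1\times\{o_R\}$ is the slope
\[ \mu_R\pm\Big(n_k-\sum_j n_j\Big)u , \]
where $\mu_R$ is a fixed slope meeting $u$ once, $k$ is the outermost chord of $\partial R$, and $j<k$ runs over its other chords. We can make all these slopes long. Then $N\sim N\setminus\gamma\sim N(\Ecal)$.
\end{proof}

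\subsection{Separating the ends}

\begin{prop}\label{prop:generic}
Let $M$ be a one-cusped hyperbolic manifold and let $u$ be any slope. Then $M$ contains a family of at least two disjoint lines which is generic for $u$ and whose exterior is a handlebody.
\end{prop}

\begin{proof}
Start with the edges of the Epstein--Penner decomposition \cite{ep}. Their exterior is a neighborhood of the dual graph, hence a handlebody. There are at least two edges. Indeed, the dihedral angles of an ideal polyhedron with $f$ faces add up to $(f-2)\pi$, so a single edge would force a single tetrahedron, and this occurs only for the non-orientable Gieseking manifold. We shall make the family generic by sliding lines over one another, which does not change the homeomorphism type of the exterior.

Let $e$ be a line of the current family. Choose an auxiliary slope for which not all ends have the same level, and use its coordinates for the moment. Some end $x$ of $e$ and some end $y$ of another line $e'$ lie on consecutive distinct levels; otherwise every end would belong to $e$. We may assume that $w=\im(y-x)>0$ and that no level lies strictly between. Other ends may share the level of $x$ or $y$, but they do not lie on $\sigma_n$. Let $e_n$ be the projection of the geodesic from $x$ to $y+n$. It has the ends (\ref{eqn:ends}), and its semicircular part lies exactly over $\sigma_n$.

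\medskip
\noindent\textit{Claim.} For all large $|n|$ of a suitable sign, $\sigma_n$ is disjoint on the cusp torus from the point $p_n$ and from the short segment $[y^*,q_n]$.

\begin{proof}[Proof of Claim]
We must consider points $p+tb/v_n$ with $0\le t\le 1$, where $(p,b)$ is $(x^*,a(e))$ or $(y^*,-a(e'))$. Only the lifts of $p$ with $\im p=\im x$ or $\im p=\im y$ matter. Put $d=p-x$ or $d=p-y-n$ accordingly. Then $d$ lies in a fixed coset of $\Zbb$ in $\mathbb{R}$ which does not contain $0$. The point lies on the straight line through $\sigma_n$ exactly when
\begin{equation}\label{eqn:hit}
t\,\im\big(b\,\overline{v_n}/v_n\big)=dw .
\end{equation}
The numbers $\overline{v_n}/v_n$ are distinct points of the unit circle tending to $1$. So for $t=1$ the left side converges and takes each value at most twice. It therefore eventually avoids the discrete set of values of the right side. This settles $p_n$.

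Now consider the segment. If $\im b=0$, then the left side of (\ref{eqn:hit}) tends to $0$ uniformly in $t$, while $|dw|$ is bounded below. If $\im b\neq0$, then $\im(b/v_n)$ has the sign of $n\im b$ for large $|n|$. We choose the sign of $n$ so that the segment points out of the strip containing $\sigma_n$.
\end{proof}

By the Claim, $e_n$ is a line disjoint from all lines other than $e$. Replace $e$ by $e_n$, and consider the ideal triangle with vertices $\infty$, $x$, $y+n$. Its spike at $y+n$ projects to a thin band between $e_n$ and $e'$, ending over $[y^*,q_n]$. This band is embedded and its interior misses the new family, so we can slide the end $q_n$ back along $e'$. The vertical wall over $\sigma_n$ misses the ray over $p_n$, so we can then retract the semicircle. The result is a small perturbation of $e$. Hence the exterior is still a handlebody.

We return to the levels of $u$. The arguments of the $v_n$ are distinct modulo $\pi$. Hence, for $b\neq0$, the displacement $b/v_n$ is parallel to $u$ for at most one $n$. So for large $|n|$ the levels of $p_n$ and $q_n$ differ from those of all the other ends. They also differ from each other if $a(e)+a(e')\neq0$. Composing the maps (\ref{eqn:a}) gives $a(e_n)=-a(e)a(e')/v_n^2$, and a change of auxiliary slope multiplies all the numbers $a(\cdot)$ by a common factor. Thus after one replacement $|a(e)|$ is smaller than for any other line, and in a second replacement we have $a(e)+a(e')\ne0$. Treating each line in turn, we obtain a generic family.
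\end{proof}

\section{Closures of a graph}\label{sec:closures}

\subsection{Hyperbolic graphs}

From now on, a \emph{graph} is a connected trivalent graph with at least four vertices. It is \emph{3-connected} if it cannot be disconnected by removing at most two edges. For trivalent graphs, this implies that the graph is simple and 3-vertex-connected.

Let $\Gamma$ be a graph in a closed oriented 3-manifold. The meridians of its edges form a pants decomposition of the boundary of its exterior. Let $X_\Gamma$ be the exterior with these meridians deleted. We call $\Gamma$ \emph{hyperbolic} if $X_\Gamma$ has a complete hyperbolic metric of finite volume with geodesic boundary, or equivalently if the double of $X_\Gamma$ is hyperbolic \cite[\S2.1]{hhmp}. The boundary of $X_\Gamma$ consists of thrice-punctured spheres, which we call \emph{pants}.

\begin{exam}\label{ex:block}
The planar complete graph $K_4\subset S^3$ is hyperbolic. We call $B=X_{K_4}$ a \emph{block}. It is the double of the regular ideal octahedron along four alternate faces; see \cite{agol,ct}. It can also be written as
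\[ B=(Q\times[0,1])\setminus\big(c\times\{0\}\cup c'\times\{1\}\big), \]
where $Q$ is a four-punctured sphere and $c,c'$ are curves on $Q$ meeting essentially in two points. Every automorphism of $K_4$ is induced by isometries of $B$ of both orientations.
\end{exam}

\begin{defn}
A \emph{closure} of a hyperbolic graph $\Gamma$ is a connected manifold obtained from $X_\Gamma$ and finitely many blocks by gluing all the pants in pairs by orientation-reversing isometries.
\end{defn}

Each bijection between the punctures of two pants is induced by exactly one such isometry, and every closure is a hyperbolic manifold (cf.\ \cite{adams}).

As in \cite{ct}, we record gluings by polyhedra; see \cite{matveev} for background. A \emph{$\Gamma$-polyhedron} is a compact connected polyhedron $P$ with one marked point whose link is identified with $\Gamma$, such that every other link is a circle, a theta graph, or $K_4$. The unmarked points with link $K_4$ are the \emph{ordinary vertices}, and the marked point is also counted as a vertex. Let $\Sing(P)$ be the set of points whose link is not a circle. It consists of the vertices and of \emph{edges}, which are intervals or circles. Three \emph{sheets} meet along each edge. The components of $P\setminus\Sing(P)$ are the \emph{regions}. We call $P$ \emph{special} if all regions are disks and all edges are intervals.

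A special $\Gamma$-polyhedron $P$ determines a closure $N(P)$. Take $X_\Gamma$ for the marked point and a block for each ordinary vertex. Then glue two pants for each edge, matching their punctures as the sheets are matched. Every closure arises in this way. The regions of $P$ correspond to the cusps of $N(P)$. The pants meet a cusp torus in disjoint parallel Euclidean geodesics, in the cyclic order in which the edges occur around the region.

\subsection{Attaching disks}

All paths in $P$ will avoid the vertices and cross the edges transversally, from one sheet to another. A \emph{curve} is an embedded closed path. Attaching a disk along a curve $\delta$ gives a $\Gamma$-polyhedron $P_\delta$, with a new ordinary vertex at each point of $\delta\cap\Sing(P)$. It is special if $P$ is special and $\delta$ meets $\Sing(P)$.

\begin{lem}\label{lem:once}
Let $P$ be special, and let $\delta$ be a curve which meets $\Sing(P)$ and crosses each edge at most once. Then $N(P_\delta)\sim N(P)$.
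\end{lem}

\begin{proof}
Each crossing selects a pants $F\subset N(P)$ and two of its punctures. Let $\Ecal$ consist of the simple geodesics in these pants that join the selected punctures. The pants are distinct, so $\Ecal$ is a family of disjoint lines. It is generic for the slopes of the punctures. The arcs of $\delta$ in the regions define a connected pairing.

Consider a product neighborhood of one of these pants $F$. It is the exterior of a planar theta graph. Removing the line in $F$ adds a planar edge joining two different edges of the theta graph, and so turns the product into a block. The four pants of this block are the two parallel copies of $F$ and the pants $F_x,F_{x^*}$ at the ends of the line. In $N(\Ecal)$ the last two are glued according to the arcs of $\delta$, with the meridians corresponding to the new disk. Thus $N(\Ecal)=N(P_\delta)$, and Proposition \ref{prop:lines} applies.
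\end{proof}

\begin{defn}
A special $\Gamma$-polyhedron, or the corresponding closure, is \emph{ample} if each edge is crossed exactly once by some closed path.
\end{defn}

In a 3-connected graph there is a cycle through a given vertex that misses another given vertex. Applying this to the link of a vertex of $P$, we see that the condition holds for every edge with an ordinary endpoint, and for all edges if $\Gamma$ is 3-connected. In particular, if $P$ is ample and $\delta$ meets $\Sing(P)$, then $P_\delta$ is ample.

\begin{prop}\label{prop:disk}
If $P$ is ample and $\delta$ is any curve meeting $\Sing(P)$, then $N(P_\delta)\sim N(P)$.
\end{prop}

\begin{proof}
We use induction on the number of crossings of $\delta$ minus the number of edges it meets. If this is zero, Lemma \ref{lem:once} applies. Otherwise, choose a point $p$ between two consecutive crossings on an edge. Take a closed path that crosses this edge only at $p$, from a sheet $s$ to a sheet $s'$. Let $\beta$ be a small circle about $p$ in the union of $s$ and the third sheet, disjoint from $\delta$.

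Let $P'$ be either $P$ or $P_\delta$. We claim that $N(P'_\beta)\sim N(P')$. Consider the closed paths in $P'$ that cross the edge through $p$ only at $p$, from $s$ to $s'$, and choose one, $\alpha$, with the fewest crossings. It visits each region at most once and crosses each edge at most once, since a repetition would allow a shortcut. So we may take $\alpha$ to be a curve meeting $\beta$ in a single point, which lies in $s$. Then $\beta$ crosses each edge of $P'_\alpha$ at most once, and $\alpha$ crosses each edge of $P'_\beta$ at most once. By Lemma \ref{lem:once},
\[ N(P')\sim N(P'_\alpha)\sim N((P'_\alpha)_\beta)=N((P'_\beta)_\alpha)\sim N(P'_\beta). \]

The circle $\beta$ subdivides the edge, so the inductive hypothesis applies to $\delta$ in $P_\beta$. Hence $N(P)\sim N(P_\beta)\sim N((P_\beta)_\delta)=N((P_\delta)_\beta)\sim N(P_\delta)$.
\end{proof}

Now let $P$ be an arbitrary $\Gamma$-polyhedron. A finite system of curves in general position, each meeting $\Sing(P)$, is \emph{filling} if attaching disks along all of them gives an ample polyhedron. Such systems exist. Choose arcs cutting the regions into disks, extend them slightly across $\Sing(P)$, and take the boundaries of thin bands about them; then add a small circle about a point of each edge. Let $[P]$ be the equivalence class of the resulting closure.

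By Proposition \ref{prop:disk}, enlarging a filling system does not change this class. Taking the union of two systems, we see that $[P]$ is well defined. It is the class of $N(P)$ when $P$ is ample. Moreover,
\begin{equation}\label{eqn:disk}
[P_\delta]=[P]\quad\text{for every curve }\delta .
\end{equation}
To see this, choose a filling system for $P$ one of whose curves crosses $\delta$. It is also filling for $P_\delta$, and Proposition \ref{prop:disk} compares the two closures.

\subsection{Band moves}

Let $\alpha_1,\alpha_2$ be disjoint closed arcs in edges of $P$, and let $W_i$ be a sheet along $\alpha_i$. Let $\beta_1,\beta_2$ be disjoint arcs with interiors in regions, which join the endpoints of $\alpha_1$ to those of $\alpha_2$ and leave $\alpha_i$ through sheets other than $W_i$. The \emph{band move} detaches $W_1$ and $W_2$ along $\alpha_1$ and $\alpha_2$, and connects them by a band whose sides are attached along $\beta_1$ and $\beta_2$.

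This move does not change $[P]$. Indeed, push the interior of $\alpha_i$ into $W_i$ to get an arc $\alpha_i'$. The move amounts to attaching a disk along the curve $\alpha_1'\cup\beta_1\cup\alpha_2'\cup\beta_2$ and then removing the two disks bounded by $\alpha_i\cup\alpha_i'$. So (\ref{eqn:disk}) applies three times.

\begin{thm}\label{thm:closure}
Any two ample closures of a hyperbolic graph $\Gamma$ are equivalent.
\end{thm}

\begin{proof}
\textit{Claim 1.} $[P]$ depends only on a regular neighborhood of $\Sing(P)$.

\begin{proof}[Proof of Claim 1]
Suppose two sheets $W_1,W_2$ of an edge belong to different regions. Take $\alpha_1,\alpha_2$ on this edge and nested arcs $\beta_1,\beta_2$ in the third sheet, and perform the band move. Then perform a second one, which detaches the new band along $\beta_1,\beta_2$ and attaches another along $\alpha_1,\alpha_2$. The neighborhood of the singular set is restored, and the two regions have been joined. Since the complement of the vertices is connected, we can in this way reduce to a single region.

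Next take $\alpha_1,\alpha_2$ on one edge, with $W_1$ and $W_2$ the same sheet. Let $\beta_1$ join their initial points in a second sheet, and let $\beta_2$ join their terminal points in the third. In the disk formed by these two sheets, the new singular arc is an embedded zigzag, isotopic to the old arc. So the only effect of this move is to add a crosscap to the region.

Thus we may assume that the only region is a non-orientable surface of any prescribed large genus. Every homeomorphism of the boundary of such a surface extends to the surface, and the claim follows.
\end{proof}

A neighborhood of a singular set without circle edges is described by a \emph{gluing pattern}: a set of vertices, a pairing of their half-edges, and a bijection of sheets for each pair. We allow disconnected patterns, since a single region makes the polyhedron connected.

\medskip
\noindent\textit{Claim 2.} Gluing patterns with the same vertices give the same class.

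\begin{proof}[Proof of Claim 2]
There are at least two edges, because $\Gamma$ has at least four vertices. Choose $\alpha_1,\alpha_2$ in distinct edges $F,G$, and choose any sheets $W_1,W_2$. If there is a single region of large genus, then disjoint arcs $\beta_1,\beta_2$ exist with any prescribed endpoints on its boundary. The band move cuts $F$ and $G$ and joins the two halves of $F$ to the two halves of $G$. Both ways of joining occur, and the two new bijections are arbitrary, except that they match $W_1$ with $W_2$.

These moves connect all pairings of the half-edges. Moreover, suppose we change the bijection along $F$ by exchanging the two sheets other than $W_1$. The possible outcomes of the move stay the same, so the class is unchanged. Since $W_1$ is arbitrary, we can change the bijection along any edge at will.
\end{proof}

Finally, a polyhedron with a single region contains a curve crossing the singular set exactly once. By (\ref{eqn:disk}) we can therefore add one ordinary vertex without changing the class. Together with Claim 2, this proves the theorem.
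\end{proof}

We denote the equivalence class of the ample closures of $\Gamma$ by $\cl{\Gamma}$.

\section{Heegaard graphs of a closed manifold}\label{sec:heegaard}

\subsection{Least area surfaces}

We first recall two results. The existence of the least area maps in the first one is proved in \cite{sy}.

\begin{thm}[{\cite[Theorems 5.1 and 6.2]{fhs}}]\label{thm:fhs}
Let $Z$ be a closed orientable irreducible Riemannian 3-manifold, and let $T\subset Z$ be a closed orientable incompressible surface of positive genus. A least area map homotopic to the inclusion of $T$ is either an embedding or a double cover of an embedded one-sided surface $K$. In the second case $T$ bounds a twisted $I$-bundle over a surface isotopic to $K$. The images of two such maps are disjoint or equal.
\end{thm}

\begin{thm}[{\cite[Theorem 8.1]{ms}}]\label{thm:ms}
Let $T$ be a closed orientable surface of positive genus. Every smooth action of a finite group on $T\times[0,1]$ is conjugate to one that preserves the product structure.
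\end{thm}

The use of least area surfaces to realize a hidden symmetry, as in the next proof, is due to Ruberman \cite{ruberman}.

\begin{prop}\label{prop:crosscap}
Let $V$ be a cusped hyperbolic manifold, and let $S\subset V$ be a properly embedded, $\pi_1$-injective, twice-punctured projective plane whose group is geometrically finite. Let $k\subset S$ be a one-sided simple closed curve such that $V\setminus k$ is hyperbolic. Then $V\setminus k\cong V\setminus\gamma$ for a simple closed geodesic $\gamma$. In particular, $V\setminus k\sim V$.
\end{prop}

\begin{proof}
The group $A=\pi_1(S)$ is free on elements $g,h$, where $g$ is represented by $k$ and the punctures are represented by $gh$ and $gh^{-1}$. Lift $g$ and $h$ to $\mathrm{SL}(2,\Cbb)$. Since $A$ is torsion-free,
\[ \tr(gh)+\tr(gh^{-1})=\tr(g)\tr(h)\neq0 . \]
Both terms on the left are $\pm2$, so they are equal. Hence the irreducible pairs $(g,h)$ and $(g,h^{-1})$ have the same character, and some $r\in\mathrm{PSL}(2,\Cbb)$ satisfies
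\[ rgr^{-1}=g,\qquad rhr^{-1}=h^{-1}. \]
As $r^2$ centralizes $A$, the element $r$ is a half-turn. As it commutes with $g$, the element $g$ is loxodromic and has the same axis. Let $\gamma$ be the closed geodesic of $g$ in $V$.

The map $r$ induces an involution of the convex core $C$ of $\Hbb^3/A$, which exchanges the cusps of $gh$ and $gh^{-1}$. A free Kleinian group of rank two has at most three cusps, so a further cusp of $C$, if there is one, is preserved by $r$. Choose cusp neighborhoods of $V$, disjoint from $\gamma$, on whose boundaries the two punctures of $S$ have equal length. By geometric finiteness we may take them so small that their preimage meets $C$ only in the cusps of $C$, and that $C$ is there the quotient of a slab between two vertical planes, possibly equal. This part of $C$ is $r$-invariant.

In each cusp of $V$, replace the metric $dt^2+e^{-2t}|dz|^2$ by $dt^2+\varphi(t)^2|dz|^2$, where $\varphi$ is positive and convex, equals $e^{-t}$ near $t=0$, and is constant near $t=1$. Cut at $t=1$ and double. We obtain a closed non-positively curved manifold $Z$, which contains the double $\widehat S$ of $S$. Let $Z'$ be the cover of $Z$ corresponding to $\pi_1(\widehat S)$.

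Vertical planes remain totally geodesic in the new metric. Hence two truncated copies of $C$, glued along the two cusps belonging to the punctures of $S$, form a compact locally convex space $\widehat C\simeq\widehat S$. It follows that $\widehat S$ is $\pi_1$-injective, that $\widehat C$ embeds in $Z'$, and that the preimage of $\widehat C$ in the universal cover is convex. The involution $r$ acts isometrically on a neighborhood of $\widehat C$.

\medskip
\noindent\textit{Claim.} There is an $r$-invariant surface $S'\subset\widehat C$, carrying $\pi_1(Z')$, which projects homeomorphically onto a surface in $Z$ isotopic to $\widehat S$.

\begin{proof}[Proof of Claim]
Let $T$ be the boundary of a regular neighborhood of $\widehat S$. The other side of $T$ is not an $I$-bundle, since $S$ is not a virtual fiber. Let $f_1:T\to Z'$ be the lift of a least area map homotopic to $T\subset Z$. The distance to $\widehat C$ is subharmonic along $f_1$, hence constant. The constant is zero: $f_1(T)$ meets the part of curvature $-1$, so otherwise the nearest point retraction would strictly decrease the area. Thus $f_2=r\circ f_1$ is defined. It has the same area as $f_1$. Since $r$ preserves the orientation subgroup $\pi_1(T)$ of $\pi_1(\widehat S)$, it is homotopic to $f_1$ after reparametrization. So $f_2$ also projects to a least area map.

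By Theorem \ref{thm:fhs} and \cite[Corollary 5.5]{waldhausen}, the image of $f_i$ in $Z$ either is isotopic to $\widehat S$, or bounds an $I$-bundle isotopic to the regular neighborhood of $\widehat S$. Let $U_i\subset Z'$ be the corresponding lift of this surface or $I$-bundle. Its frontier is $f_i(T)$, and its complement is connected and unbounded. Every component of $Z'\setminus\widehat C$ is unbounded, so $U_i\subset\widehat C$ and $r(U_1)=U_2$.

The sets $U_1$ and $U_2$ meet, because the one-sided surface $\widehat S$ has non-zero self-intersection modulo $2$ in $Z'$. Their frontiers are disjoint or equal by Theorem \ref{thm:fhs}. So one of them contains the other, and applying $r$ gives $U_1=U_2$. If this is a surface, we are done. Otherwise apply Theorem \ref{thm:ms} to its double cover $T\times[0,1]$ and to the group formed by the lifts of $1$ and $r$. The middle surface descends to an $r$-invariant core $S'$ of $U_1$. Any two cores of a twisted $I$-bundle are isotopic \cite{waldhausen}.
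\end{proof}

Lift $r$ to the convex set covering $\widehat C$ so that it fixes the axis of $g$. The fixed set of this lift is convex, so it is exactly the axis. The lift restricts to an involution of the plane covering $S'$, whose fixed set is a point or a line. That set is $g$-invariant, so it is the whole axis. Since $g$ is primitive in $\pi_1(\widehat S)$, it follows that $\gamma$ is a fixed circle of $r$ on $S'$. In particular, $\gamma$ is simple. Homotopic essential simple closed curves on a surface are isotopic, so $\gamma$ is isotopic to $k$ in $Z$.

Hence $Z\setminus\gamma\cong Z\setminus k$, preserving orientation. The doubling tori cut both manifolds into hyperbolic pieces. By the uniqueness of the torus decomposition, the pieces $V\setminus\gamma$ and $V\setminus k$ are homeomorphic, again preserving orientation.
\end{proof}

\subsection{Flips}

Fix a closed hyperbolic manifold $Y$. A \emph{Heegaard graph} is a graph $\Gamma\subset Y$ whose exterior $H$ is a handlebody. We put $\Sigma=\partial H$.

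\begin{lem}\label{lem:criterion}
Let $\Gamma$ be a Heegaard graph. If no meridian bounds a disk in $H$ and no meridians of two distinct edges cobound an annulus in $H$, then $\Gamma$ is hyperbolic. These conditions hold if $\Gamma$ is 3-connected.
\end{lem}

\begin{proof}
We use Thurston's hyperbolization theorem in the form of \cite[\S2.1]{hhmp}: a graph with at least four vertices is hyperbolic if its exterior is irreducible and atoroidal, no sphere meets it once, and every sphere meeting it twice bounds a ball that it meets in an unknotted arc.

The only case left to check is a sphere meeting one edge twice. One side $W$ of this sphere meets $\Gamma$ in a single arc. The exterior of the arc in $W$ is bounded by a torus in $H$. This torus does not lie in a ball, because it contains a meridian, so it bounds a solid torus. Thus $\pi_1(W)$ is cyclic. Since $Y$ is hyperbolic, $W$ is a ball, and the arc is unknotted.

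For the last assertion, such a disk or annulus caps off to a sphere. This sphere separates $Y$, so it disconnects $\Gamma$ along at most two edges.
\end{proof}

Let $c$ be the meridian of an edge that is not a loop. Together with the two adjacent pants, it forms a four-punctured sphere $Q$. Replacing $c$ by any essential non-peripheral curve $c'\subset Q$ gives the meridians of another graph with the same exterior. We call this a \emph{flip} if $c$ and $c'$ meet twice.

\begin{prop}\label{prop:flip}
If two 3-connected Heegaard graphs $\Gamma$ and $\Gamma'$ differ by a flip, then $\cl{\Gamma}=\cl{\Gamma'}$.
\end{prop}

\begin{proof}
Identify $Q$ with the unit sphere minus the points $(\pm1,\pm1,0)/\sqrt2$, so that $c$ and $c'$ are the great circles $x_1=0$ and $x_2=0$. Let $\tau$ be the antipodal map. Let $X$ be the exterior $H$ with all meridians except $c$ deleted. Close up the pants of $X$ with blocks in any connected way, and identify $Q$ with itself by $\tau$. This gives an oriented manifold $V$, which contains the twice-punctured projective plane $S=Q/\tau$ and the one-sided curves $k=c/\tau$ and $k'=c'/\tau$.

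Since $\tau$ exchanges the two pants of $Q\setminus c$, the manifold $V\setminus k$ is a closure of $\Gamma$. Likewise $V\setminus k'$ is a closure of $\Gamma'$. Both are ample. Attaching a disk along a small circle about a point of an edge creates new regions, so we may choose the blocks so that $V$ has at least four ends. By Proposition \ref{prop:crosscap}, it remains to show that $V$ is hyperbolic and that $S$ is $\pi_1$-injective and geometrically finite.

Let $T\subset V$ be a sphere or a torus transverse to $S$. The curves of $T\cap S$ are two-sided in $S$, so they bound disks in the projective plane. Hence their complement in $S$ contains a one-sided simple closed curve. This curve is isotopic to $k$ or $k'$, because $\tau$ acts on the slopes of $Q$ by $s\mapsto-s$. So $T$ can be isotoped into one of the hyperbolic manifolds $V\setminus k$ and $V\setminus k'$. It follows that $V$ is irreducible and contains no essential torus. A Seifert manifold with at least four boundary components does contain one, so $V$ is hyperbolic \cite{thurston82}.

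A compression of $Q$ in $X$ would produce a disk or an annulus excluded by Lemma \ref{lem:criterion}, as the four punctures belong to distinct edges. The pants used in the gluing are also incompressible. So $S$ is $\pi_1$-injective, and it is disjoint from an essential thrice-punctured sphere, which we may take to be totally geodesic \cite{adams}. Hence the limit set of $\pi_1(S)$ is not the whole sphere. Thus $S$ is not a virtual fiber, and its group is geometrically finite \cite{bonahon,canary}.
\end{proof}

The curves on $Q$ fall into three \emph{types}, according to how they divide the punctures into pairs. The abstract graph depends only on the type.

\begin{cor}\label{cor:types}
Suppose that at least two types give 3-connected graphs. Then all curves on $Q$ that give 3-connected graphs give the same class.
\end{cor}

\begin{proof}
The flips are the edges of the Farey graph. The neighbors of a vertex form a path whose vertices have the other two types. So the subgraph spanned by any two types is connected.
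\end{proof}

\subsection{Stabilizations}

Let $\Gamma$ be a Heegaard graph, and let $\beta\subset\Sigma$ be an embedded arc whose endpoints lie on the meridians of two different edges. Push its interior into $H$, and extend its ends to $\Gamma$ through the meridian disks. We obtain a Heegaard graph $\Gamma+\beta$, whose Heegaard splitting is a stabilization of that of $\Gamma$. If $\Gamma$ is 3-connected, then so is $\Gamma+\beta$.

\begin{prop}\label{prop:stab}
If $\Gamma$ is 3-connected, then $\cl{\Gamma+\beta}=\cl{\Gamma}$.
\end{prop}

\begin{proof}
Suppose first that $\beta$ lies in a single pants. Then $\Gamma+\beta$ is obtained by replacing a vertex with a triangle, so $X_{\Gamma+\beta}$ is the union of $X_\Gamma$ and a block. A closure of $\Gamma+\beta$ is then a closure of $\Gamma$, and we are done.

In general, any motion of the two endpoints $p,q$ in $\Sigma$ drags $\beta$ along. Call a motion \emph{allowed} if one endpoint stays on a meridian $c$ while the other travels in $\Sigma\setminus c$ from a meridian to a meridian. An allowed motion does not change $\cl{\Gamma+\beta}$. To see this, we may assume that the moving point stays in one pants. The graphs before and after then differ only in the four-punctured sphere formed by this pants and the foot of the new edge. Its three types correspond to attaching the new edge to the three edges at that vertex. At least two of these edges do not carry the fixed endpoint, so Corollary \ref{cor:types} applies.

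Let $p$ lie on the meridian $c$. We can bring $\beta$ into a single pants by moving $q$ along a path in $\Sigma\setminus\{p\}$: first back along $\beta$, then out to a neighboring meridian. It remains to write this motion in terms of allowed ones.

Let $\eta$ be an arc in a pants from $p$ to another meridian $c'$, and homotope the path of $q$ off $\eta$. Each pants has a boundary meridian other than $c$ and $c'$. Whenever the path passes through a pants, insert a detour to such a meridian, avoiding $\eta$. The path now breaks into pieces each of which either misses $c$, or misses $c'$ and has its ends off $c$. The former are allowed. For the latter, move $p$ along $\eta$ to $c'$, move $q$ along the piece, and move $p$ back. These three motions are allowed. Since the piece is disjoint from $\eta$, their composition is homotopic to the motion of $q$ alone.
\end{proof}

\begin{thm}\label{thm:heegaard}
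The class $\cl{\Gamma}$ is the same for all hyperbolic Heegaard graphs $\Gamma$ of $Y$.
\end{thm}

\begin{proof}
An \emph{enlargement} of a Heegaard graph is the result of finitely many operations $\Gamma\mapsto\Gamma+\beta$. In the first two claims the graphs need not be hyperbolic.

\medskip
\noindent\textit{Claim 1.} Any two enlargements of $\Gamma$ have a common enlargement.

\begin{proof}[Proof of Claim 1]
By induction, it suffices to obtain a common graph from $\Gamma+\beta$ and $\Gamma+\beta'$ in one step each. Let $e$ be the edge given by $\beta$. Make $\beta'$ miss the feet of $e$, and push it into a thin half-ball in $H$ disjoint from $e$. This gives $(\Gamma+\beta)+\beta'$. A disk between $e$ and $\Sigma$ can be isotoped off the half-ball, keeping $e$ fixed. So $e$ is boundary parallel in the exterior of $\Gamma+\beta'$, and its ends still lie on different edges.
\end{proof}

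\noindent\textit{Claim 2.} If $\Gamma$ and $\Gamma'$ differ by a flip, then they have 3-connected enlargements that differ by a flip.

\begin{proof}[Proof of Claim 2]
Arcs that do not end on the flipped edge $e_0$ can be added to both graphs at once. After adding one, there are at least nine edges; call these edges and their vertices \emph{old}. Now join every two old edges other than $e_0$ by a new edge.

Suppose that either resulting graph is divided into two sides by cutting at most two edges. At least six old edges other than $e_0$ are uncut. They are pairwise joined, so they all lie on the first side. Every half-edge at an old vertex on the second side then accounts for a separate cut, except that $e_0$ is uncut if both of its ends lie there. This would give at least three cuts, so the second side contains no old vertex. It is therefore a single subinterval of an old edge. But a new edge leaves this interval, which gives a third cut.
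\end{proof}

Every graph admits a flip, so every Heegaard graph $\Gamma$ has a 3-connected enlargement $\Gamma^+$. By Claim 1 and Proposition \ref{prop:stab}, the class $\cl{\Gamma^+}$ depends only on $\Gamma$ and is unchanged by enlarging $\Gamma$. By Claim 2 and Proposition \ref{prop:flip}, it is unchanged by flips. Any two Heegaard splittings of $Y$ have a common stabilization \cite{singer}, and any two trivalent spines of a handlebody are related by flips \cite{luo,ishii}. So all 3-connected Heegaard graphs give the same class.

\medskip
\noindent\textit{Claim 3.} Let $\Gamma$ be a hyperbolic Heegaard graph, and let $\Gamma'$ be obtained from it by a flip. Then there is a hyperbolic Heegaard graph $\Gamma''$, abstractly isomorphic to $\Gamma'$, with $\cl{\Gamma''}=\cl{\Gamma}$.

\begin{proof}[Proof of Claim 3]
Let the flip replace $c$ by $c'$. Glue the block of Example \ref{ex:block} to $X_\Gamma$ along $(Q\setminus c)\times\{0\}$. The result $X^+$ is hyperbolic with geodesic boundary. It is homeomorphic to $X_{\Gamma'}$ minus a copy of $c$ pushed into the interior. Filling this torus cusp along the slope $1/n$, relative to the surface framing, gives $X_{\Gamma_n}$. Here $\Gamma_n$ is the flip of $\Gamma$ given by the image of $c'$ under $n$ Dehn twists about $c$, in the appropriate direction. It is abstractly isomorphic to $\Gamma'$.

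Theorem \ref{thm:thurston}, applied to the double of $X^+$, shows that $\Gamma_n$ is hyperbolic for large $n$. Glue a new block to each pants of $X^+$ and close up. This gives an ample closure of $\Gamma$, and for large $n$ an ample closure of $\Gamma_n$ is a long filling of it.
\end{proof}

Any spine can be made 3-connected by flips, since its handlebody has a 3-connected spine. Following such a sequence of abstract graphs with Claim 3, we find for each hyperbolic Heegaard graph a 3-connected one in the same class.
\end{proof}

We denote the class in Theorem \ref{thm:heegaard} by $\kappa(Y)$.

\subsection{Main theorem}

\begin{thm}\label{thm:main}
Any two hyperbolic manifolds are related by a finite sequence of hyperbolic drillings and fillings, each along one simple closed geodesic.
\end{thm}

\begin{proof}
Let $M$ be a one-cusped hyperbolic manifold, and let $Y$ be a hyperbolic manifold obtained by Dehn filling $M$ along a slope $u$. We do not assume that the core is a geodesic. We first show that
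\begin{equation}\label{eqn:main}
M\in\kappa(Y).
\end{equation}
Let $\Ecal$ be the family given by Proposition \ref{prop:generic}. Extend its truncated lines to the core of the solid torus through meridian disks. Since $\Ecal$ is generic, the union of these arcs with the core is a trivalent graph $\Gamma$. It is a Heegaard graph of $Y$, and $X_\Gamma=X(\Ecal)$.

\medskip
\noindent\textit{Claim 1.} $\Gamma$ is hyperbolic.

\begin{proof}[Proof of Claim 1]
Suppose that $\Delta$ is a disk or an annulus as in Lemma \ref{lem:criterion}. The meridians of the lines are trivial in $\pi_1(M)$, and the level curves are not. So $\partial\Delta$ consists of curves of one kind.

If they are meridians of lines, lift $\Delta$ to $\Hbb^3$ and cap it off with meridian disks. We get a closed surface that meets some lifted line exactly once, which is impossible.

If they are level curves, lift $\Delta$ to $\Hbb^3/\langle u\rangle$. Both boundary curves lie on the horospherical annulus at $\infty$. They come from different gaps, so the subannulus between them contains an end. The union of this subannulus with $\Delta$ is a closed surface that meets the vertical line through that end exactly once. This is impossible, since $H_2(\Hbb^3/\langle u\rangle;\Zbb/2)=0$.
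\end{proof}

\noindent\textit{Claim 2.} $\Ecal$ has a connected pairing, and the manifold $M(\Ecal)$ that it defines is an ample closure of $\Gamma$.

\begin{proof}[Proof of Claim 2]
Choose the chords one at a time. As long as at least four ends are unpaired, some two consecutive unpaired ends do not bound the same path of lines and chords. Join such a pair. At the last step, join the remaining two ends. The chords are disjoint and the pairing is connected.

By Claim 1, $M(\Ecal)$ is a closure of $\Gamma$ with no blocks. The edges of its polyhedron correspond to the chords. There is one region for each region of the disk, and one further region, formed by the meridians of the lines, which is adjacent to every edge. There are at least two chords, so each chord shares a region of the disk with another one. This gives a closed path crossing exactly these two edges, once each.
\end{proof}

By Proposition \ref{prop:lines} we have $M\sim M(\Ecal)\in\cl{\Gamma}=\kappa(Y)$, which proves (\ref{eqn:main}).

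Now let $Y$ be any closed hyperbolic manifold. A shortest closed geodesic $\gamma$ of $Y$ is simple. Applying (\ref{eqn:main}) to $Y\setminus\gamma$, we see that $\kappa(Y)$ is the class of $Y$ itself. So (\ref{eqn:main}) says that a one-cusped hyperbolic manifold is equivalent to each of its Dehn fillings that is hyperbolic.

Fix a closed hyperbolic manifold $Y_0$ with an orientation-reversing isometry, such as the double of a compact one with geodesic boundary. By Theorem \ref{thm:hw}, every closed hyperbolic manifold is equivalent to $Y_0$ or to its mirror image, and hence to $Y_0$. Finally, a cusped manifold is equivalent to a closed one by Theorem \ref{thm:thurston}.
\end{proof}

In particular, the Hoffman--Walsh graph stays connected when we keep only the surgeries that are geodesic on both sides.

\begin{cor}\label{cor:closed}
Any two closed hyperbolic manifolds are joined by a sequence $Y_0,\dots,Y_m$ of closed hyperbolic manifolds such that, for each $i$, there are simple closed geodesics $\gamma_i\subset Y_{i-1}$ and $\gamma_i'\subset Y_i$ with $Y_{i-1}\setminus\gamma_i\cong Y_i\setminus\gamma_i'$.
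\end{cor}

\begin{proof}
Join them by a sequence $N_0,\dots,N_m$ as in Theorem \ref{thm:main}. Each cusp that occurs is created by a drilling and persists until it is filled. Assign one slope to it for this whole period, and let $Y_i$ be the closed manifold obtained by filling $N_i$ along the assigned slopes.

Suppose that $N_i=N_{i-1}\setminus\gamma$; the other case is symmetric. If the slopes are sufficiently long, then $Y_{i-1}$ and $Y_i$ are hyperbolic with geodesic cores. The metrics of the fillings converge smoothly on compact sets as the slopes grow, so $\gamma$ is also isotopic to a simple closed geodesic in $Y_{i-1}$. Its complement is homeomorphic to the complement of one of the cores in $Y_i$.
\end{proof}

\end{document}
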